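\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\op}{\mathrm{op}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
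\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Two-term semiclassical spectral asymptotics for local magnetic Schr\"odinger operators with H\"older continuous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the localised sum of negative eigenvalues of operators in $L^2(\R^d)$, $d\geq3$, that agree with a magnetic Schr\"odinger operator in a classically allowed region. Both potentials are only assumed to be H\"older continuous, with an arbitrarily small exponent. We find the term that follows the Weyl term when the potentials are rough. It is an explicit, positive, non-local quadratic expression in the electric and magnetic fields, and its size is the square of the $L^2$ modulus of continuity of the potentials at scale $\hbar$. Consequently the Weyl remainder determines the regularity of the potentials. In particular, the sharp remainder estimate holds if and only if both fields are locally square integrable.
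\end{abstract}

\section{Introduction}
The subject of this paper is the semiclassical behaviour of operators $\mathcal H_\hbar$ in $L^2(\R^d)$, $d\geq3$, which on an open set $\Omega$ act as
\begin{equation*}
H_\hbar=(-i\hbar\nabla-a)^2+V .
\end{equation*}
Here $V$ is the electric potential and $a$ is the magnetic vector potential, with field $\B=(\partial_ia_j-\partial_ja_i)_{i<j}$. Put $g_0=\mathbf 1_{(-\infty,0]}$ and $g_\gamma(t)=t_-^\gamma$ for $\gamma\in(0,1]$. For smooth potentials and $\varphi\in C_0^\infty(\Omega)$ one has the sharp asymptotics
\begin{equation}\label{eq:sharp}
\Tr[\varphi g_\gamma(\mathcal H_\hbar)]=\frac1{(2\pi\hbar)^d}\int_{\R^{2d}}g_\gamma(p^2+V(x))\varphi(x)\,dxdp+\mathcal O(\hbar^{1+\gamma-d}).
\end{equation}
This goes back to Helffer and Robert \cite{HR} for global traces and to Sobolev \cite{So} for local ones. Mikkelsen \cite{Mi1} proved \eqref{eq:sharp} for smooth $a$ and $V\in C^{5,\kappa}$ with $\kappa>\gamma$, assuming $d\geq4$ if $\gamma>0$.

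Results of this type bound the remainder from above for a class of potentials. They do not tell us how much regularity is really needed, nor what replaces \eqref{eq:sharp} when that regularity is missing. We answer both questions in the classically allowed region for $\gamma=1$. In this case the trace is, up to sign, the local energy of a Fermi gas.

\subsection{The main results}
\begin{assumption}\label{A:main}
Let $\Omega\subset\R^d$ be open and bounded, $d\geq3$, $\kappa\in(0,1)$ and $M\geq1$. Let $U=(V,a):\Omega\to\R^{1+d}$ satisfy $\norm U_{C^\kappa(\Omega)}\leq M$ and $\diver a=0$. Suppose that
\begin{enumerate}[label=$\roman*)$]
\item $\mathcal H_\hbar$ is self-adjoint in $L^2(\R^d)$ and $\mathcal H_\hbar\geq-M$,
\item $C_0^\infty(\Omega)$ is contained in the domain of $\mathcal H_\hbar$, and $\mathcal H_\hbar u=H_\hbar u$ for $u\in C_0^\infty(\Omega)$,
\item $V\leq-1/M$ in $\Omega$.
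\end{enumerate}
\end{assumption}
The condition $\diver a=0$ only fixes the gauge. A H\"older continuous vector potential can be brought to this form by a gauge transformation of class $C^{1,\kappa}$, which does not change the traces.

We measure the roughness of the potentials on a set $K\subset\Omega$ by
\begin{equation*}
\omega_\hbar(K)^2=\hbar^2+\hbar^{-d}\int_K\int_{\Omega\cap B(x,\hbar)}|U(x)-U(y)|^2\,dydx,\qquad \omega_\hbar=\omega_\hbar(\Omega).
\end{equation*}
For a function $g$ let $W_g(t)=(2\pi)^{-d}\int g(p^2+t)\,dp$, and define the response functions
\begin{equation}\label{eq:Lambda}
\begin{aligned}
\Lambda_e^g(t,k)&=\frac1{2|k|^2}\int_0^1\big[W_g''(t)-W_g''(t+s(1-s)|k|^2)\big]\,ds,\\
\Lambda_m^g(t,k)&=\frac1{|k|^2}\int_0^1\big[W_g'(t+s(1-s)|k|^2)-W_g'(t)\big]\,ds .
\end{aligned}
\end{equation}
We omit the index $g$ when $g=g_1$. Thus $W(t)$ is a positive multiple of $t_-^{1+d/2}$. Fix a real $\vartheta\in C_0^\infty(B(0,1))$ with $\norm\vartheta_{L^2}=1$ and put $\vartheta_{x,L}(y)=L^{-d/2}\vartheta((y-x)/L)$. With $\mathcal F$ the unitary Fourier transform, let
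\begin{equation*}
Q_\hbar(\varphi)=\hbar^2\int_{\R^{2d}}\varphi(x)\Big[\Lambda_e(V(x),\hbar\xi)\,\big|\mathcal F[\vartheta_{x,\sqrt\hbar}\nabla V](\xi)\big|^2+\Lambda_m(V(x),\hbar\xi)\,\big|\mathcal F[\vartheta_{x,\sqrt\hbar}\B](\xi)\big|^2\Big]dxd\xi .
\end{equation*}
The fields $\nabla V$ and $\B$ are in general only distributions. Finally, denote the normalised Weyl remainder by
\begin{equation*}
R_\hbar(\varphi)=\int\varphi(x)W(V(x))\,dx-\hbar^d\Tr[\varphi g_1(\mathcal H_\hbar)].
\end{equation*}

\begin{thm}\label{T:main}
There is $\sigma=\sigma(d,\kappa)\in(0,1)$ with the following property. Suppose that Assumption~\ref{A:main} holds and let $\varphi\in C_0^\infty(\Omega)$. Then for all $\hbar\in(0,\hbar_0]$
\begin{equation}\label{eq:main}
\big|R_\hbar(\varphi)-Q_\hbar(\varphi)\big|\leq C\Big(\frac{\hbar}{\omega_\hbar}\Big)^{\sigma}\omega_\hbar^2 .
\end{equation}
Moreover $|Q_\hbar(\varphi)|\leq C\omega_\hbar^2$. If $\varphi\geq0$, and $\varphi>0$ on a compact set $K$, then
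\begin{equation}\label{eq:coercive}
\omega_\hbar(K)^2\leq C\big(Q_\hbar(\varphi)+\hbar^2\big).
\end{equation}
The constants $C$ and $\hbar_0$ depend only on $d$, $\kappa$, $M$, $\Omega$, $\vartheta$, $\varphi$ and $K$.
\end{thm}

\begin{remark}
Unless $U\in H^1_{loc}(\Omega)$, the factor $\hbar/\omega_\hbar$ tends to zero. As an example take $a=0$ and $V=V_0+\sum_{j\geq1}2^{-js}\cos(2^jx_1)$, where $s\in(0,1)$ and $V_0$ is smooth and sufficiently negative. The window separates the frequencies $2^j\geq\hbar^{-3/4}$, and the others contribute $o(\hbar^{2s})$. Hence
\begin{equation*}
R_\hbar(\varphi)=\frac{\hbar^{2s}}2\int\varphi(x)\sum_{j\in\mathbb Z}(2^j\hbar)^{2-2s}\Lambda_e(V(x),2^j\hbar e_1)\,dx+o(\hbar^{2s}).
\end{equation*}
The second term has a fractional order and a coefficient that is periodic in $\log\hbar$. It is an analogue for potentials of the term that Berry \cite{Be} proposed for fractal boundaries.

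For smooth potentials $\hbar^{-2}Q_\hbar(\varphi)$ tends to $\int\varphi\,(-\frac1{12}W'''(V)|\nabla V|^2+\frac16W''(V)|\B|^2)$. These are the usual gradient correction and Landau's diamagnetic term. The error in \eqref{eq:main} is then of order $\hbar^2$ as well. This is unavoidable, because periodic orbits contribute at this order for the harmonic oscillator.
\end{remark}

The next result gives the exact order of the remainder for an individual potential, and the converse of \eqref{eq:sharp}.

\begin{thm}\label{T:converse}
Suppose that Assumption~\ref{A:main} holds for all small $\hbar$, with $U$ and $M$ independent of $\hbar$.
\begin{enumerate}[label=$\roman*)$]
\item Let $U\notin H^1_{loc}(\Omega)$, and let $0\leq\varphi\in C_0^\infty(\Omega)$ be positive on a compact set $K$ with $\omega_\hbar\leq C\omega_\hbar(K)$. Then $R_\hbar(\varphi)/Q_\hbar(\varphi)\to1$ as $\hbar\to0$, and $c\,\omega_\hbar^2\leq R_\hbar(\varphi)\leq C\omega_\hbar^2$ for small $\hbar$.
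\item The sharp asymptotics \eqref{eq:sharp} with $\gamma=1$ hold for all $\varphi\in C_0^\infty(\Omega)$ if and only if $V\in H^1_{loc}(\Omega)$ and $\B\in L^2_{loc}(\Omega)$. This regularity follows already if they hold along one fixed sequence $\hbar_n\to0$.
\item Let $s\in(0,1)$. Then $R_\hbar(\varphi)=\mathcal O(\hbar^{2s})$ for all $\varphi\in C_0^\infty(\Omega)$ if and only if $U$ belongs locally to the Besov space $B^s_{2,\infty}$.
\item Let $\gamma\in[0,1)$. If for every $\varphi\in C_0^\infty(\Omega)$ the asymptotics \eqref{eq:sharp} hold for $\mathcal H_\hbar-E$, uniformly in $E\in[-M,0]$, then $U$ belongs locally to $B^{(1+\gamma)/2}_{2,\infty}$.
\end{enumerate}
\end{thm}

In contrast to \cite{Mi1,So}, we do not treat turning points or fields whose strength grows as $\hbar\to0$. For $\gamma<1$ we only claim the necessary condition in $iv)$.

\subsection{Previous results and outline of the paper}
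The leading term is known under minimal assumptions \cite{Fr}. Sharp remainders for non-smooth coefficients were obtained by Zielinski \cite{Zi} and by Bronstein and Ivrii \cite{BI}; see also \cite{Iv}. The result of \cite{BI} for the counting function needs first derivatives with a logarithmic modulus of continuity. For the sum of the negative eigenvalues on $\R^d$, $d\geq4$, the sharp remainder was proved for $V\in C^{2,1}$ in \cite{Mi2}. Rough magnetic fields are studied in \cite{EFS,Iv2}, where the field energy is added and one minimises over $a$. These works bound the remainder from above. We know of no earlier result that identifies a second term caused by roughness of the potentials, or that deduces regularity from \eqref{eq:sharp}.

There are two closer relatives of our theorems. The functions \eqref{eq:Lambda} express Lindhard's response of the free Fermi gas \cite{Li}, and Hohenberg and Kohn \cite{HK} suggested using this response at the local density to resum the gradient expansion. Frank, Lewin, Lieb and Seiringer \cite{FLLS} justified the second order formula for a fixed potential $tV$ on a constant background as $t\to0$. In our problem the amplitude is fixed and all length scales between $\hbar$ and $1$ are present. Secondly, Smith and Zworski \cite{SZ} showed that expansions of the heat trace characterise the Sobolev regularity of a potential. They also rely on the sign of a quadratic term. The heat trace, however, has no singularity at the Fermi level, and this singularity is our main difficulty.

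Section~\ref{S:pre} fixes notation and introduces a rescaled model operator. Section~\ref{S:aux} contains Hilbert--Schmidt estimates for its resolvent. They combine a bound of Agmon--H\"ormander type \cite{AH}, valid after removing a subspace of controlled dimension, with an operator version of velocity averaging \cite{GLPS,DL}. In Section~\ref{S:Fermi} we show that a thin energy window around the Fermi level contributes less than $\omega_\hbar^2$. There we integrate by parts in the momentum, as is usual under microhyperbolicity \cite{DS,Iv}, but we need no derivatives of the potentials. Section~\ref{S:model} computes the remaining contribution and solves the model problem. The theorems are proved in Section~\ref{S:proof}.

\section{Preliminaries}\label{S:pre}
The operator, trace and Hilbert--Schmidt norms are $\norm\cdot_\op$, $\norm\cdot_1$ and $\norm\cdot_2$. A norm without index is the $L^2$ norm of a function. For an operator with kernel $Y(x,y)$ we put
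\begin{equation*}
\tn Y^2=\iint\jb{x-y}^2|Y(x,y)|^2\,dxdy,\qquad\jb x=(1+|x|^2)^{1/2}.
\end{equation*}
We write $p=-i\nabla$, and we use the letter $D$ when this operator acts on a potential or a symbol. The left quantisation is denoted by $\Op$, and $\Delta_yF=F(\cdot+y)-F$. By Plancherel's theorem
\begin{equation}\label{eq:modulus}
\hbar^{-d}\int_{|y|<\hbar}\norm{\Delta_yF}^2\,dy\asymp\int\min(1,\hbar^2|\xi|^2)\,|\mathcal F[F](\xi)|^2\,d\xi .
\end{equation}
We fix an even $\zeta\in C_0^\infty((-1,1))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-\frac12,\frac12]$.

Three standard facts will be used. The first is the Helffer--Sj\"ostrand formula \cite{DS},
\begin{equation}\label{eq:HS}
f(H)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde f(z)(H-z)^{-1}\,d^2z,\qquad f\in C_0^\infty(\R).
\end{equation}
Here the extension $\tilde f$ is supported close to $\supp f$ and satisfies $|\bar\partial\tilde f|\leq C_N|\im z|^N$. For the other two facts let $H=(p-a)^2+V$ have bounded potentials and let $H+C\geq c>0$. By the diamagnetic inequality, $\norm{\psi(H+C)^{-n}}_2\leq C'\norm\psi$ for $n>d/4$. Finally, $\cos(t\sqrt{H+C})$ enlarges supports by at most $|t|$.

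\subsection{The model operator and approximation of the potentials}
After localisation and the dilation $x\mapsto\hbar x$ we will be in the following situation. It is assumed until the end of Section~\ref{S:model}.

\begin{assumption}\label{A:model}
Let $0<\hbar\leq\omega\leq1$ and $\E=\hbar^{-d}\omega^2$. Let $U=(V,a)$ and $\varphi$ be real functions on $\R^d$ such that
\begin{enumerate}[label=$\roman*)$]
\item $\diver a=0$ and $|a|+|V+E|\leq\epsilon_0$ for some $E\in[1/M,M]$, where $\epsilon_0=\epsilon_0(d,M)$ is small,
\item $\norm{\Delta_yU}_{L^\infty}\leq C(\hbar|y|)^\kappa$ and $\norm{\Delta_yU}^2\leq C\jb y^2\E$ for all $y$,
\item $\varphi$ is supported in a ball of radius $C/\hbar$ and $|\partial^\alpha\varphi|\leq C_\alpha\hbar^{|\alpha|}$.
\end{enumerate}
\end{assumption}
The model operator is $H=(p-a)^2+V=p^2-2a\cdot p+q$, where $q=|a|^2+V$. Its domain is $H^2(\R^d)$, and $a\cdot p=p\cdot a$. Constants may depend on those in Assumption~\ref{A:model}, while exponents depend only on $d$ and $\kappa$. In Sections~\ref{S:pre}--\ref{S:Fermi} we take
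\begin{equation*}
|\re z|\leq\epsilon_0,\qquad\delta=|\im z|\in(0,1],\qquad G=(H-z)^{-1},\qquad H'=H-\re z,\qquad\D=(\E/\delta)^{1/2}.
\end{equation*}

A \emph{coefficient} is a fixed real polynomial $F$ in $V$, $a$, $\varphi$ and $(z-V)^{-1}$. Coefficients are bounded and satisfy the estimates in $ii)$. A \emph{multiplier} is an operator $m=m(p)$ with a fixed real $m\in C_0^\infty(\R^d)$. The kernel of $[F,m]$ is $F(x)-F(y)$ times a Schwartz function of $x-y$. Together with $\diver a=0$ this gives
\begin{equation}\label{eq:slow}
\tn{[F,m]}\leq C\E^{1/2},\qquad[H,m]=[q,m]-2\sum_j[a_j,p_jm].
\end{equation}

For $0<k\leq C$ put $F_{\leq k}=\zeta(|D|/k)F$. The functions $F-F_{\leq k}$ and $k^{-|\alpha|}\partial^\alpha F_{\leq k}$, $\alpha\neq0$, are averages of $\Delta_yF$ against Schwartz kernels of width $1/k$. Hence each such function $f$ satisfies
\begin{equation}\label{eq:LP}
\norm f_{L^\infty}\leq C\min(1,(\hbar/k)^\kappa),\qquad\norm f\leq Ck^{-1}\E^{1/2}.
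\end{equation}

Fix $k_*$ so large that $H_*=H+k_*^2\mathbf 1_{\{|p|\leq k_*\}}\geq2$ and $k_*^2\geq8M$. A \emph{cut-off} is a multiplier $\chi$ that equals $1$ for $|p|\leq k_*$.

\begin{lemma}\label{L:UV}
Let $\chi$ be a cut-off, $m$ a multiplier with $\chi m=m$, and $P=\mathbf 1_{[-1,1]}(H)$. Then
\begin{equation*}
\norm{(1-\chi)P}_2+\delta\norm{\jb p(1-\chi)Gm}_2\leq C\E^{1/2}.
\end{equation*}
\end{lemma}
\begin{proof}
We have $H_*(1-\chi)=(1-\chi)H-[H,\chi]$. Thus $Y=(1-\chi)P$ solves $Y=H_*^{-1}YHP-H_*^{-1}[H,\chi]P$. Iteration gives a geometric series, so $\norm Y_2\leq\norm{[H,\chi]}_2$. Also $(1-\chi)Gm=-(H_*-z)^{-1}[H,\chi]Gm$. Now use \eqref{eq:slow}.
\end{proof}

\section{Auxiliary estimates}\label{S:aux}
\subsection{Local bounds for the resolvent}
A rough potential may trap waves, so we cannot expect the local bounds of the free resolvent. They do hold after a perturbation of controlled rank.

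\begin{lemma}\label{L:local}
For every $z$ there is an orthogonal projection $\pi$ of rank at most $C\E/\delta$ such that $\G=G(1-\pi)$ satisfies
\begin{align}
\norm{\G g}_{H^1(B(x,\ell))}^2&\leq C\ell\delta^{-1}\norm g^2\qquad\text{for all }x\in\R^d,\ \ell\geq1,\label{eq:AH}\\
\norm{Y\G}_2&\leq C\delta^{-1/2}\tn Y,\label{eq:good}
\end{align}
and $\norm{(1-\chi)\G}_\op\leq C$ for every cut-off $\chi$. Consequently
\begin{equation}\label{eq:full}
\delta\norm{YG}_2+\delta\norm{GY}_2\leq C\delta^{1/2}\tn Y+C\norm Y_\op\D .
\end{equation}
\end{lemma}
\begin{proof}
Write $1=m_0+\sum_{i=1}^{2d}m_i$, where $m_0$ vanishes for $|p^2-E|\leq E/2$. Each $m_i$ with $i\geq1$ is a multiplier supported in $\{|p|\leq k_*\}$ and in a half-space $\{\pm p_j\geq2c\}$, with $c=c(d,M)$. Put $T_i=[H,m_i]$ and, for $u\in H^2$,
\begin{equation*}
N(u)=\norm{H'u}+\sum_{i\geq1}\norm{T_iu}.
\end{equation*}
Then $\norm{H'm_iu}\leq CN(u)$ for all $i\geq0$. Since $\epsilon_0$ is small, ellipticity gives $\norm{m_0u}_{H^2}\leq CN(u)$.

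Let $w=m_iu$ have spectrum in, say, $\{p_1\geq2c\}$. Choose a real Schwartz function $s_0$ with spectrum in $[-c,c]$ and $s_0\geq1$ on $[-1,1]$. Let $s(y)=\ell^{-1/2}s_0((y_1-x_1)/\ell)$, and let $S=\int_{-\infty}^{y_1}s^2$, which is uniformly bounded. Then $i[H',S]=2s(p_1-a_1)s$, and $sw$ has spectrum in a bounded part of $\{p_1\geq c\}$. If $\epsilon_0\leq c/2$, it follows that
\begin{equation*}
\norm{sw}_{H^1}^2\leq C\langle w,i[H',S]w\rangle\leq C\norm w\norm{H'w}.
\end{equation*}
Summing over $i$ we obtain
\begin{equation}\label{eq:apriori}
\norm u^2_{H^1(B(x,\ell))}\leq C\ell\big(\norm uN(u)+N(u)^2\big).
\end{equation}

Let $Z=\sum_{i\geq1}(T_iG)^*T_iG$ and $\tilde\G=G(1+Z)^{-1/2}$. For $u=\tilde\G g$ we have $\norm u\leq\norm g/\delta$ and $N(u)\leq C\norm g$. So \eqref{eq:AH} and the bound with $1-\chi=(1-\chi)m_0$ hold for $\tilde\G$. A dyadic summation gives $\norm{\jb{\cdot-x}^{-1}u}^2\leq C\norm g^2/\delta$. Since
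\begin{equation}\label{eq:rows}
\norm{Y\tilde\G}_2^2=\int\sup_{\norm g=1}|Y\tilde\G g(x)|^2\,dx,
\end{equation}
the Cauchy--Schwarz inequality gives \eqref{eq:good} for $\tilde\G$.

Now take $Y=T_i$. By \eqref{eq:slow} we get $\Tr[Z(1+Z)^{-1}]\leq C\E/\delta$. Hence $\pi=\mathbf 1_{(1,\infty)}(Z)$ has the stated rank. The bounds pass to $\G=\tilde\G(1+Z)^{1/2}(1-\pi)$. For \eqref{eq:full} write $G=\G+G\pi$, and take adjoints for the second term.
\end{proof}

\begin{lemma}\label{L:count}
Let $|\psi|\leq1$ be supported in a ball of radius $C/\hbar$. Then for $\delta\in(0,1]$
\begin{equation*}
\norm{\psi\mathbf 1_{[-\delta,\delta]}(H)}_2^2\leq C\hbar^{-d}(\delta+\omega).
\end{equation*}
\end{lemma}
\begin{proof}
By monotonicity we may assume $\delta\geq\omega$. Take $z=i\delta$. By Lemma~\ref{L:UV} and \eqref{eq:full}, the left-hand side is at most $C\delta^2\norm{\psi\chi G}_2^2+C\E\leq C\delta\hbar^{-d}+C\E/\delta$.
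\end{proof}

\subsection{An averaging estimate}
A component of the potential with frequency $k\gg\delta$ is resonant only for a small fraction of the directions of motion. This improves \eqref{eq:good} when there is a resolvent on both sides.

\begin{lemma}\label{L:average}
There is $c>0$ such that for every coefficient $F$, multiplier $m$ and $0<k\leq C$, the operator $T=[F_{\leq k}-F_{\leq k/2},m]$ satisfies
\begin{equation*}
\delta\norm{\G^*T\G}_2\leq C\big((\hbar/k)^\kappa+\delta/k\big)^c\,\D .
\end{equation*}
\end{lemma}
\begin{proof}
Let $\epsilon=(\hbar/k)^\kappa+\delta/k$. By \eqref{eq:good} we may assume $\epsilon<1$. Let $\theta\in[\epsilon^{1/4},1]$ be a parameter and put $\ell=\theta^{-2}$. Put
\begin{equation*}
f=k(F_{\leq k}-F_{\leq k/2}),\qquad f^*=|f|*k^d\jb{k\,\cdot}^{-d-1}.
\end{equation*}
By \eqref{eq:LP}, both functions have $L^2$ norm at most $C\E^{1/2}$ and supremum at most $C\epsilon k$.

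The symbol of $T$ is $\mu(D,p)f(x)$, where $\mu(\xi,p)$ equals $(m(p)-m(p+\xi))/k$, smoothly cut off to $|\xi|\asymp k$. It vanishes for $|p|\geq C$. For $b\in\R^d$ with $|b|\leq C$ let $\nu=2(p-b)\cdot\xi+|\xi|^2$, and define
\begin{equation*}
r(x,p,b)=\Big[\zeta\Big(\frac\nu{\theta k}\Big)\mu\Big](D,p,b)f(x),\qquad
\alpha(x,p,b)=\Big[\frac{1-\zeta(\nu/\theta k)}\nu\,\mu\Big](D,p,b)f(x).
\end{equation*}
The two symbols in brackets are bounded by $C$ and $C/(\theta k)$ respectively. Each $\xi$-derivative costs a factor $(\theta k)^{-1}$, and each derivative in $(p,b)$ costs $\theta^{-1}$. In particular, the convolution kernel of the first one is $\mathcal O(k^d\jb{\theta kx}^{-N})$ for all $N$, and
\begin{equation}\label{eq:symbols}
|\partial_x^j\partial_{p,b}^lr|+\theta k|\partial_x^j\partial_{p,b}^l\alpha|\leq C_{jl}\,\theta^{-d-1-l}k^jf^*(x).
\end{equation}

\emph{The non-resonant part.} Let $b(x)=a_{\leq k}(x)$, $\mathsf a(x,p)=\alpha(x,p,b(x))$ and $A=\Op(\mathsf a)$. Since $\diver a=0$,
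\begin{equation*}
[H,A]=\Op\big((2(p-a)\cdot D_x+D_x^2)\mathsf a\big)-2\sum_j[a_j,Ap_j]+[q,A].
\end{equation*}
The kernels of $A$ and $Ap_j$ are bounded by $C\theta^{-C}k^{-1}f^*(x)\jb{x-y}^{-d-3}$. The $L^2$ bound on $f^*$ gives $\tn A\leq C\theta^{-C}k^{-1}\E^{1/2}$. The supremum bound on $f^*$ and Assumption~\ref{A:model}~$ii)$ show that the two commutator terms have $\tn\cdot$-norm at most $C\theta^{-C}\epsilon\E^{1/2}$.

By \eqref{eq:LP} we have $|a-b|\leq C\epsilon$ and $|\partial^jb|\leq C\epsilon k^j$ for $j\geq1$. Up to an error of the same size as before, we may therefore replace $a$ by $b$ in the first term and drop the derivatives falling on $b$. What is left is $T-\Op(r(x,p,b(x)))$.

Divide $\R^d$ into cubes $I$ with side $\ell/k$ and centres $x_I$. On any fixed dilate of $I$ the oscillation of $U$ is at most $C\epsilon\ell\leq C/\ell$. Let $X$ be the operator whose symbol for $x\in I$ is $r_I(x,p)=r(x,p,a(x_I))$. Using \eqref{eq:symbols} once more, we get
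\begin{equation*}
T=[H,A]+X+Y,\qquad\tn Y\leq C\theta^{-C}\epsilon\E^{1/2}.
\end{equation*}
We have $\G^*[H,A]\G=(H'\G)^*A\G-(A^*\G)^*H'\G$ and $\norm{H'\G}_\op\leq1$. Since $\delta/k\leq\epsilon$, \eqref{eq:good} yields
\begin{equation}\label{eq:nonres}
\delta\norm{\G^*T\G}_2\leq C\theta^{-C}\epsilon\D+\norm{X\G}_2 .
\end{equation}

\emph{The resonant part.} By \eqref{eq:symbols}, $|X(x,y)|\leq C_N\theta^{-d-1}f^*(x)\jb{\theta(x-y)}^{-N}$. By \eqref{eq:good}, multiplying this kernel by $\zeta_x(y)=\zeta(|y-x|/\ell)$ changes $\norm{X\G}_2$ by at most $C\theta\D$.

Let $x\in I$ and $u=\G g$ with $\norm g=1$, and put $h_I(p)=|p-a(x_I)|^2+V(x_I)-\re z$. From \eqref{eq:AH} and $\ell\delta\leq C$ we get $\norm{\zeta_xu}^2\leq C\ell/\delta$ and
\begin{equation*}
\norm{h_I(p)\zeta_xu}\leq\norm{H'u}+C\ell^{-1}\norm u_{H^1(B(x,\ell))}\leq C(\ell\delta)^{-1/2}.
\end{equation*}
By the Cauchy--Schwarz inequality in $p$,
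\begin{equation}\label{eq:shell}
|X(\zeta_xu)(x)|^2\leq\frac C\delta\int_{|p|\leq C}|r_I(x,p)|^2\,\frac{\ell\,dp}{1+\ell^2h_I(p)^2}.
\end{equation}
The measure on the right has bounded mass. It gives mass at most $C\theta$ to any slab of thickness $C\theta$, because for $d\geq3$ such a slab meets a sphere of radius $\varrho$ in a set of area at most $C\theta\varrho^{d-2}$.

In the definition of $r_I$ split $f=\mathbf 1_{3I}f+\mathbf 1_{(3I)^c}f$. By the decay of the convolution kernel, the second part contributes at most $C\theta f^*(x)$ for $x\in I$. To the first part we apply Plancherel's theorem in $x$. For each $\xi$ the symbol $\zeta(\nu/\theta k)\mu$ is supported in a slab of thickness $C\theta$ in $p$. Hence the integral over $I$ of the right-hand side of \eqref{eq:shell} is at most $C\theta\delta^{-1}\int_{3I}(|f|^2+|f^*|^2)$. Summing over $I$ as in \eqref{eq:rows} gives $\norm{X\G}_2\leq C\theta^{1/2}\D$. We insert this in \eqref{eq:nonres} and let $\theta$ be a small power of $\epsilon$.
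\end{proof}

\subsection{Commutators with the resolvent}
We call coefficients and multipliers \emph{slow letters}, and we call $G$ and $p_jG$ \emph{resolvent letters}. A resolvent letter is \emph{normalised} by multiplying it by $\delta$. Slow letters and normalised resolvent letters are uniformly bounded. Put
\begin{equation*}
\tau=\min\big(1,\delta+(\hbar/\delta)^\kappa\big),\qquad\eta=\eta(\delta)=\tau^{c_0},
\end{equation*}
where $c_0\in(0,\frac12]$ is fixed in the next proof. An operator is called \emph{small} if its Hilbert--Schmidt norm is at most $C\eta\D$. Note that $\E^{1/2}=\delta^{1/2}\D\leq\eta\D$. Thus commutators of slow letters are small.

\begin{proposition}\label{P:comm}
Let $\su$ and $\su'$ be finite sums of products $Fm$, and let $\sL$ be a normalised resolvent letter. Then
\begin{enumerate}[label=$\roman*)$]
\item $\norm{[\su,\sL]}_2\leq C\D$,
\item $[\su,\sL]$ is the sum of a small operator and an operator of norm at most $C\eta$,
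\item $[\su',[\su,\sL]]$ is small.
\end{enumerate}
\end{proposition}
\begin{proof}
Call an operator $Y$ \emph{weak} if the functions $f_y(x)=Y(x,x-y)$ satisfy, for all $N$,
\begin{equation*}
\norm{f_y}_{L^\infty}\leq C_N\tau^{1/2}\jb y^{-N},\qquad\norm{f_y}+\tau^{-1/2}\norm{\nabla f_y}\leq C_N\delta^{-1}\E^{1/2}\jb y^{-N}.
\end{equation*}
We claim that, up to a small operator, $[\su,\sL]$ is a finite sum of terms
\begin{equation}\label{eq:weak}
S\,Y\,\delta G\,S',
\end{equation}
where $Y$ is weak and $S,S'$ are products of slow and normalised letters.

The claim implies $i)$ by \eqref{eq:full}, and it implies $ii)$ because $\norm Y_\op\leq C\tau^{1/2}$. For $iii)$ apply the Leibniz rule to \eqref{eq:weak}. If the commutator falls on a letter, the result is small by $i)$ and the bound on $\norm Y_\op$. At the point $(x,x-y)$, the kernels of $[F,Y]$ and $[m,Y]$ are
\begin{equation*}
(F(x)-F(x-y))f_y(x)\qquad\text{and}\qquad\int\check m(y')\,\Delta_{-y'}f_{y-y'}(x)\,dy',
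\end{equation*}
where $\check m$ is the convolution kernel of $m$. As $\hbar^\kappa\leq\tau$, we get $\tn{[\su',Y]}\leq C\tau^{1/2}\delta^{-1}\E^{1/2}$. So $[\su',Y]\delta G$ is small by \eqref{eq:full}.

We now prove the claim. Let $k_0=\delta\tau^{-1/2}\in[\delta,\tau^{1/2}]$, and split every coefficient as $F=F_\flat+F_\sharp$ with $F_\flat=F_{\leq k_0}$. By \eqref{eq:LP}, the operators $\delta^{-1}(\partial^\alpha F_\flat)m$, $\alpha\neq0$, and $\delta^{-1}[F_\flat,m]$ are weak. By \eqref{eq:LP} and \eqref{eq:full}, $\delta F_\sharp mG$ and $\delta GF_\sharp m$ are small. We also note that
\begin{equation}\label{eq:pG}
\norm{p_jGS}_2\leq C\norm S_2+C\norm{GS}_2
\end{equation}
for any $S$, since $p_jG=p_j(H+i)^{-1}(1+(z+i)G)$. We treat the two terms of $[Fm,\sL]=[F,\sL]m+F[m,\sL]$ separately.

By Lemma~\ref{L:UV} we may insert a cut-off in front of $Gm$ at the cost of a small error. Together with \eqref{eq:pG} this shows that $[F_\sharp,\sL]m$ is small. Moreover $[F_\flat,p_j]=i\partial_jF_\flat$ and
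\begin{equation*}
[F_\flat,G]=G\big(-2i\nabla F_\flat\cdot(p-a)-\Delta F_\flat\big)G .
\end{equation*}
After inserting the cut-off, $[F_\flat,\sL]m$ is therefore a sum of terms \eqref{eq:weak}.

Next, $[m,\sL]=\sL[H,m]G$. Splitting the coefficients in \eqref{eq:slow} gives $[H,m]=T_\flat+T_\sharp$, where $\delta^{-1}T_\flat$ is weak and $\tn{T_\sharp}\leq C\E^{1/2}$. By \eqref{eq:pG} it remains to show that $X=\delta GT_\sharp G$ is small. Note that $X=\delta[m,G]-\delta GT_\flat G$ is uniformly bounded.

Let $1\leq\beta\leq\tau^{-1/4}$ and $\delta'=\beta\delta\leq\tau^{3/4}$. Let $\G$ be the operator of Lemma~\ref{L:local} at the point $\re z+i\delta'$. Then, for some $c_1\in(0,\frac14]$,
\begin{equation}\label{eq:sharpT}
\delta'\norm{\G^*T_\sharp\G}_2\leq C\tau^{c_1}(\E/\delta')^{1/2}.
\end{equation}
For $\tau=1$ this is \eqref{eq:good}. For $\tau<1$ we decompose $F_\sharp$ into the dyadic pieces $k=2k_0,4k_0,\dots,k_1$ and the rest $F-F_{\leq k_1}$, where $k_1$ is comparable to a large constant. By Lemma~\ref{L:average} the dyadic pieces contribute at most
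\begin{equation*}
C\big((\hbar/k_0)^\kappa+\delta'/k_0\big)^c(\E/\delta')^{1/2}\leq C\tau^{c/4}(\E/\delta')^{1/2}.
\end{equation*}
The rest satisfies $\chi[F-F_{\leq k_1},m]\chi=0$ for a fixed cut-off $\chi$. Since $(1-\chi)\G$ is bounded, it contributes at most $C\E^{1/2}\leq C\tau^{3/8}(\E/\delta')^{1/2}$. This proves \eqref{eq:sharpT}.

The operators $(H'\pm i\delta')G$ have norm at most $\beta$. Hence $X$ is the sum of an operator of rank at most $C\E/\delta'$ and one with Hilbert--Schmidt norm at most $\delta\beta^2\norm{\G^*T_\sharp\G}_2$. Since $\norm X_\op\leq C$, the min-max principle for singular values gives
\begin{equation*}
\norm X_2^2\leq C\E/\delta'+C\beta^2\tau^{2c_1}\E/\delta'=C(\beta^{-1}+\beta\tau^{2c_1})\D^2 .
\end{equation*}
We take $\beta=\tau^{-c_1}$ and $c_0=c_1/2$.
\end{proof}

\section{Traces near the Fermi level}\label{S:Fermi}
A \emph{word} is a product $X=X(z)$ of letters that contains a block $m\varphi$. It is trace class. Its \emph{degree} is the number of resolvent letters. Let $\Tr_0X$ be $(2\pi)^{-d}$ times the phase space integral of the product of the classical symbols of the letters. Here the symbol of $G$ is $(|p-a|^2+V-z)^{-1}$. We study the holomorphic function
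\begin{equation*}
\mathcal R(X)(z)=\tfrac12\big(\Tr X(z)+\overline{\Tr X(\bar z)}\big)-\Tr_0X(z).
\end{equation*}
Note that $X(\bar z)^*$ is the word $X(z)$ read backwards. By cyclicity, and because $m=\chi m$ for a suitable cut-off $\chi$, we may assume that a word begins and ends with a multiplier. In this section constants may depend on the word.

\begin{lemma}\label{L:crude}
There is $n_0=n_0(d)$ such that $|\mathcal R(X)|\leq C\delta^{-n-n_0}\E$ for every word of degree $n$.
\end{lemma}
\begin{proof}
We have $\Tr X=\int X(x,x)\,dx$. Fix $x$. Let $\sL^x$ be the letter $\sL$ with $U$ and $\varphi$ frozen at $x$, and let $\dot F=F-F(x)$. Singling out the first and the last letter that is not frozen gives
\begin{equation*}
\sL_1\cdots\sL_r=\sL_1^x\cdots\sL_r^x+\sum_i\sL^x_{<i}(\sL_i-\sL_i^x)\sL^x_{>i}+\sum_{i<j}\sL^x_{<i}(\sL_i-\sL_i^x)\sL_{i+1}\cdots\sL_{j-1}(\sL_j-\sL_j^x)\sL^x_{>j}.
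\end{equation*}
The first term produces $\Tr_0X$. With $\Xi=H-H^x=\dot q-2\dot a\cdot p=\dot q-2p\cdot\dot a$ we have
\begin{equation*}
G-G^x=-G^x\Xi G=-G\Xi G^x=-G^x\Xi G^x+G^x\Xi G\Xi G^x .
\end{equation*}
Hence the other terms are sums of operators of the two types
\begin{equation*}
m_1(p)\dot Fm_2(p),\qquad m_1(p)\dot F\,S\,\dot F'm_2(p).
\end{equation*}
Here $S$ is a product of letters, the symbols $m_i$ have compact support, and at most $n+2$ resolvents occur in total. If $m_i$ contains $n_i$ frozen resolvents, then $|\check m_i(y)|\leq C\delta^{-n_i-d-3}\jb y^{-d-3}$. A derivative with respect to the frozen values costs one more factor $\delta^{-1}$.

By the Cauchy--Schwarz inequality and Assumption~\ref{A:model}~$ii)$, the second type contributes at most $C\delta^{-n-n_0}\E$. For the reversed word we use the reversed expansion. A term of the first type and its reverse together contribute $\iint J(x,y)\Delta_yF(x)\,dxdy$, where
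\begin{equation*}
J(x,y)=\check m_1(-y)\check m_2(y)+\check m_2(-y)\check m_1(y).
\end{equation*}
The integral converges absolutely, since it contains a factor $\varphi(x)$ or $\Delta_y\varphi(x)$. As $J$ is even in $y$, the substitution $(x,y)\mapsto(x+y,-y)$ shows that it equals
\begin{equation*}
-\frac12\iint\big(J(x+y,y)-J(x,y)\big)\Delta_yF(x)\,dxdy .
\end{equation*}
The function $J$ depends on $x$ only through $(U(x),\varphi(x))$. So this expression is again quadratic in the differences and obeys the same bound.
\end{proof}

The next lemma says that three derivatives in $z$ raise the degree by only two, up to an error containing three commutators.

\begin{lemma}\label{L:parts}
For every word $X$ of degree $n$ there is a real linear combination $X'$ of words of degree at most $n+2$ such that
\begin{equation*}
|\partial_z^3\mathcal R(X)-\mathcal R(X')|\leq C\delta^{-n-3}\eta\D^2 .
\end{equation*}
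\end{lemma}
\begin{proof}
In this proof let $\partial_0=\partial_z$ and $\partial_jY=i[Y,x_j]$ for $1\leq j\leq d$. These derivations commute. The derivation $\partial_j$ generates the unitary translations $p\mapsto p+se_j$, so $\Tr\partial_jY=0$ for every word $Y$. We have $\partial_\alpha G=G\sv_\alpha G$ with $\sv_0=1$ and $\sv_j=-2(p_j-a_j)$. Thus derivatives of words are real combinations of words.

Choose a cut-off with $\chi X=X$. Put $w=z-V$, $\su_0=\chi$ and $\su_j=(2w)^{-1}(p_j-a_j)\chi$. From $H-z=(p-a)^2-w$ we get
\begin{equation}\label{eq:null}
\sum_{\alpha=0}^d\su_\alpha\sv_\alpha G=-w^{-1}\chi-w^{-1}[V,\chi]G+w^{-1}\sum_{j=1}^d[a_j,\chi](p_j-a_j)G .
\end{equation}
Consider
\begin{equation*}
\Sigma=\sum_{\alpha_1,\alpha_2,\alpha_3=0}^d\Tr\big[\su_{\alpha_1}\su_{\alpha_2}\su_{\alpha_3}\,\partial_{\alpha_1}\partial_{\alpha_2}\partial_{\alpha_3}X\big].
\end{equation*}
We compute modulo traces of words of degree at most $n+2$, which we collect in $\Tr X'$. If some $\alpha_i\neq0$, we can move $\partial_{\alpha_i}$ onto the factors $\su$. Hence $\Sigma\equiv\partial_z^3\Tr X$.

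On the other hand, the part of degree $n+3$ of $\partial_{\alpha_1}\partial_{\alpha_2}\partial_{\alpha_3}X$ is a sum of terms in which three blocks $\sv_{\alpha_i}G$ have been inserted in $X$, at places independent of the indices. For each $i$, write the product with $\su_{\alpha_i}$ at the front as the product with $\su_{\alpha_i}$ directly before $\sv_{\alpha_i}G$, plus the difference of the two. Call this difference a \emph{move}. Wherever $\su_{\alpha_i}$ stands before its block, sum over $\alpha_i$ and use \eqref{eq:null}. The first term of \eqref{eq:null} lowers the degree, and the others contain a small factor. We are left with traces of degree $n+3$ that contain $j$ small factors and $3-j$ moves, $0\leq j\leq3$.

The same computation applies to $\Tr_0$, where these remaining terms vanish. Thus $\partial_z^3\Tr_0X=\Tr_0X'$, and it suffices to bound the remaining traces by $C\eta\D^2$ after normalising the resolvent letters.

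Think of the factors as arranged on a circle. A move carries $\su$ from one place to another, along whichever of the two arcs we prefer. By telescoping, it equals a sum of terms in which one factor $\sL$ on that arc is replaced by $\pm[\su,\sL]$. We call this \emph{resolving} the move.

If $j\geq2$, two small factors give the bound. Suppose there is one small factor and at least one move. We resolve this move along the arc that avoids the small factor, treating the two terms of any other move separately. By Proposition~\ref{P:comm}~$i)$ we get a second factor with Hilbert--Schmidt norm at most $C\D$, which gives the bound.

Now let $j=0$, and resolve the first move. If the commutator falls on one of the other two factors $\su$, it is small and one move is still intact, so the previous case applies. Otherwise we obtain a factor $X_1=[\su,\sL]$ and two intact moves. Resolve the second move along the arc that avoids $X_1$. If the commutator falls on the third $\su$, it is small and we are done. Otherwise we obtain a second factor $X_2$ of the same kind, and we resolve the last move. If the commutator falls on $X_1$ or $X_2$, we use parts $i)$ and $iii)$ of Proposition~\ref{P:comm}. If it falls on another letter, we use $ii)$ for the new factor and $i)$ for $X_1$ and $X_2$. In every case the trace is at most $C\eta\D^2$.
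\end{proof}

\begin{proposition}\label{P:Fermi}
Let $f\in C_0^\infty((-1,1))$ and $f_\delta=f(\cdot/\delta)$, where $0<\delta\leq\epsilon_0$. Then
\begin{equation*}
\Big|\Tr[\varphi f_\delta(H)]-\int\varphi\,W_{f_\delta}(V)\,dx\Big|\leq C\eta(\delta)\frac\E\delta .
\end{equation*}
\end{proposition}
\begin{proof}
We use that $\eta(t)\leq\eta(\delta)\max(t/\delta,\delta/t)^{1/2}$. We claim that for $N=n_0,n_0-1,\dots,0$, all $n\geq1$ and all words of degree at most $n$,
\begin{equation}\label{eq:induction}
|\mathcal R(X)|\leq C\delta^{-n}\big(\delta^{-N}+\eta/\delta\big)\E .
\end{equation}
For $N=n_0$ this is Lemma~\ref{L:crude}. If it holds for some $N\geq1$, then Lemma~\ref{L:parts} gives
\begin{equation*}
|\partial_z^3\mathcal R(X)|\leq C\delta^{-n-3}(\delta^{1-N}+\eta/\delta)\E .
\end{equation*}
On $|\im z|=1$ every derivative of $\mathcal R(X)$ is $\mathcal O(\E)$ by Lemma~\ref{L:crude}. Three integrations along a vertical line give \eqref{eq:induction} for $N-1$.

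Since $\eta\geq\delta$, we get $|\mathcal R(\chi\varphi\chi G)|\leq C\eta\E/\delta^2$ for a cut-off $\chi$. For this word the two traces in the definition of $\mathcal R$ coincide. Formula \eqref{eq:HS} with the extension $\tilde f(z/\delta)$ now proves the assertion with $\Tr[\chi\varphi\chi f_\delta(H)]$ in place of $\Tr[\varphi f_\delta(H)]$.

Choose $\chi$ so that $\chi\chi_1=\chi_1$ for another cut-off $\chi_1$. With $P$ as in Lemma~\ref{L:UV},
\begin{equation*}
P(\varphi-\chi\varphi\chi)P=P(1-\chi)\cdot(1-\chi_1)\varphi P+P\chi\varphi(1-\chi_1)\cdot(1-\chi)P .
\end{equation*}
By Lemma~\ref{L:UV} and \eqref{eq:slow}, each of the four factors has Hilbert--Schmidt norm at most $C\E^{1/2}$. So the two traces differ by at most $C\E$.
\end{proof}

\section{Local model problem}\label{S:model}
For $L\geq1$ define
\begin{equation*}
Q_L^g=\iint\varphi(x)\Big[\Lambda_e^g(V(x),k)\big|\mathcal F[\vartheta_{x,L}\nabla V](k)\big|^2+\Lambda_m^g(V(x),k)\big|\mathcal F[\vartheta_{x,L}\B](k)\big|^2\Big]dxdk .
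\end{equation*}
With the probability density $\rho_L(k)=L^d|\mathcal F[\vartheta](Lk)|^2$, Plancherel's theorem gives
\begin{equation}\label{eq:window}
\iint\Psi(k)\,|\mathcal F[\vartheta_{x,L}F](k)|^2\,dxdk=\int(\Psi*\rho_L)(k)\,|\mathcal F[F](k)|^2\,dk .
\end{equation}
For $\Psi=\jb k^{-2}$ this is comparable to $\norm F_{H^{-1}}^2$. If $F$ is a component of $\nabla U$, then $\norm F^2_{H^{-1}}\leq C\E$ by \eqref{eq:LP}.

\begin{lemma}\label{L:Lambda}
For $t$ in a compact subset of $(-\infty,0)$, both $\Lambda_e(t,k)$ and $\Lambda_m(t,k)$ are comparable to $\jb k^{-2}$. Moreover, for $1\leq L\leq L'$,
\begin{equation*}
|Q_L-Q_{L'}|\leq C\big(L^{-1/2}+(\hbar L')^{\kappa/2}\big)\E .
\end{equation*}
\end{lemma}
\begin{proof}
Since $d\geq3$, the functions $W''$ and $-W'$ decrease strictly on $(-\infty,0]$ and vanish on $[0,\infty)$. So $\Lambda_e$ and $\Lambda_m$ are positive. They are smooth near $k=0$, where they equal $-W'''(t)/12$ and $W''(t)/6$. As $|k|\to\infty$ we have $|k|^2\Lambda_e\to W''(t)/2$ and $|k|^2\Lambda_m\to-W'(t)$. This proves the first claim.

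The functions $W'$ and $W''$ are locally H\"older continuous with exponent $\frac12$. In \eqref{eq:Lambda} the shifted terms vanish unless $s(1-s)|k|^2\leq C$. Hence $\jb k^2\Lambda$ is uniformly H\"older continuous in $(t,k)$ with exponent $\frac12$, for $\Lambda=\Lambda_e,\Lambda_m$. For a component $F$ of $\nabla V$ or $\B$ consider
\begin{equation*}
\iiint\varphi(x)\Lambda(V(x),k)\,|\mathcal F[\vartheta_{x,L}\vartheta_{x',L'}F](k)|^2\,dx'dxdk .
\end{equation*}
By \eqref{eq:window} in the variable $x'$, this equals the corresponding term of $Q_L$ up to $CL^{-1/2}\E$. On the support $|x-x'|\leq2L'$. So replacing $\varphi(x)\Lambda(V(x),k)$ by its value at $x'$ costs $C(\hbar L')^{\kappa/2}\E$. Now \eqref{eq:window} in the variable $x$ gives the term of $Q_{L'}$ up to $CL^{-1/2}\E$.
\end{proof}

\begin{lemma}\label{L:smooth}
There is $N=N(d,\kappa)$ such that the following holds. Let $g\in C^\infty(\R)$ be real and vanish on $[0,\infty)$, and let $\norm g_*$ be its $C^N$ norm on $[-M-2,0]$. Then for $\omega^{-1}\leq L\leq\hbar^{-1}$
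\begin{equation*}
\Big|\Tr[\varphi g(H)]-\int\varphi\,W_g(V)\,dx+Q_L^g\Big|\leq C\norm g_*\big((\hbar L)^\kappa+(\omega L)^{-1}\big)\E .
\end{equation*}
\end{lemma}
\begin{proof}
We normalise $\norm g_*=1$.

\emph{Expansion of the density.} Choose $f\in C_0^\infty(\R)$ with $f^{(2d)}=g$ on $[-M-1,\infty)$. Then $g(H)=\pi^{-1}\int\bar\partial\tilde f\,\partial_z^{2d}G\,d^2z$, where $z$ now ranges over a fixed bounded set. This operator has a continuous kernel.

Fix $x$ and put $t=V(x)$ and $(v,b)=U-U(x)$. A linear gauge transformation does not change $g(H)(x,x)$, and it turns $H$ into $p^2+t+\Xi$ with $\Xi=v-2b\cdot p+|b|^2$. With $G_t=(p^2+t-z)^{-1}$,
\begin{equation}\label{eq:Neumann}
G=\sum_{j<2n}(-G_t\Xi)^jG_t+(G_t\Xi)^nG(\Xi G_t)^n .
\end{equation}
For every $l$, the kernels of $G_t$ and $pG_t$ are bounded by $C_l|\im z|^{-C_l}|y|^{1-d}\jb y^{-l}$. A convolution of more than $d$ such majorants is bounded and has the same decay. Also $|(v,b)(y)|\leq C\hbar^\kappa\jb{y-x}$. Take $n>d$ with $2n\kappa\geq3$. Then the kernel of the last term of \eqref{eq:Neumann} at $(x,x)$ is $\mathcal O(\hbar^3|\im z|^{-C})$. By Cauchy's estimates the same holds for its $z$-derivatives. We sort the other terms by their degree in $(v,b)$ and obtain
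\begin{equation}\label{eq:density}
g(H)(x,x)=W_g(V(x))+\sum_{j=1}^{4n}\int J_j(V(x);y)\big[\Delta_{y_1}U(x),\dots,\Delta_{y_j}U(x)\big]\,d\nu_j(y)+\mathcal O(\hbar^3).
\end{equation}
The $\nu_j$ are fixed positive measures on $\R^{jd}$, built from the majorants. Every term contains more than $2d$ free resolvents, so the $\nu_j$ are finite and have as many moments as we need. The multilinear forms $J_j(t;y)$ are bounded together with two $t$-derivatives, because a $t$-derivative can be moved onto $f$.

Complex conjugation shows that $g(H)(x,x)$ is unchanged when $a$ is replaced by $-a$. So we may omit the terms that are odd in $a$. The term $j=1$ then involves only $V$, and its kernel is even in $y$.

We multiply \eqref{eq:density} by $\varphi$ and integrate. The terms with $j\geq3$ and the remainder contribute $\mathcal O(\hbar^\kappa\E)$. As in the proof of Lemma~\ref{L:crude}, the term $j=1$ equals
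\begin{equation*}
-\frac12\iint\Delta_y\big[\varphi J_1(V;y)\big]\Delta_yV\,dxd\nu_1=-\frac12\iint\varphi\,\partial_tJ_1(V;y)|\Delta_yV|^2\,dxd\nu_1+\mathcal O\big((\hbar^\kappa+\hbar/\omega)\E\big).
\end{equation*}
We merge it with the term $j=2$. Up to admissible errors, $\Tr[\varphi g(H)]-\int\varphi W_g(V)$ then equals
\begin{equation}\label{eq:quadratic}
\iint\varphi(x)\,J(V(x);y)\big[\Delta_{y_1}U(x),\Delta_{y_2}U(x)\big]\,d\nu(y)dx .
\end{equation}
Here $\nu$ is a measure of the same kind, and $J$ is bounded and Lipschitz continuous in $t$.

\emph{Identification of the quadratic form.} For $u=(v,b)\in L^2$ with $\diver b=0$ put
\begin{equation*}
\mathfrak q_t(u)=\iint J(t;y)[\Delta_{y_1}u,\Delta_{y_2}u]\,d\nu dx .
\end{equation*}
We claim that
\begin{equation}\label{eq:identify}
\mathfrak q_t(u)=-\int|k|^2\big(\Lambda_e^g(t,k)|\mathcal F[v]|^2+\Lambda_m^g(t,k)|\mathcal F[b]|^2\big)\,dk .
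\end{equation}
By density we may take $u$ to be a Schwartz function. Repeat the preceding computation for $U=(t,0)+su$ and $\varphi=1$. Since $|u(y)-u(x)|\leq C_l\jb{x-y}^l\jb x^{-l}$, all errors are integrable in $x$ and of order $s^3$. So $\mathfrak q_t(u)$ is the coefficient of $s^2$ in $\int[g(H)(x,x)-W_g(t+sv(x))]\,dx$.

We can also compute this coefficient by expanding around the constant $(t,0)$ in momentum space. This is ordinary second order perturbation theory, and it gives
\begin{equation*}
W_g'(t)\norm b^2-\frac12W_g''(t)\norm v^2+\frac1{2(2\pi)^d}\iint\frac{g'(|p+k|^2+t)-g'(p^2+t)}{|p+k|^2-p^2}\big|\mathcal F[v](k)-2p\cdot\mathcal F[b](k)\big|^2dpdk .
\end{equation*}
The difference quotient equals $\int_0^1g''(|p+sk|^2+t+s(1-s)|k|^2)\,ds$. We shift $p$ by $sk$ and use $k\cdot\mathcal F[b]=0$. The mixed term is then odd in $p$. Finally $\int2p_ip_jg''(p^2+t)\,dp=-\delta_{ij}\int g'(p^2+t)\,dp$. This proves \eqref{eq:identify}.

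\emph{Localisation.} Insert $1=\int\vartheta_{x',L}(x)^2dx'$ in \eqref{eq:quadratic}, and replace $\varphi(x)J(V(x);y)$ by its value at $x'$. This costs $C(\hbar L)^\kappa\E$. Let $\mathbb P$ be the projection onto divergence free fields and put $u_{x'}=(\vartheta_{x',L}V,\mathbb P(\vartheta_{x',L}a))$. Since $\norm{\nabla\vartheta_{x',L}}\leq C/L$ and $\diver a=0$,
\begin{equation*}
\norm{\vartheta_{x',L}\Delta_yU-\Delta_yu_{x'}}\leq C|y|/L .
\end{equation*}
Likewise, the gradient of the first component of $u_{x'}$ and the curl of the second differ from $\vartheta_{x',L}\nabla V$ and $\vartheta_{x',L}\B$ by $\mathcal O(1/L)$ in $L^2$. Moreover $|\supp\varphi|L^{-2}\leq C(\omega L)^{-2}\E$. By the Cauchy--Schwarz inequality, \eqref{eq:quadratic} therefore equals $\int\varphi(x')\mathfrak q_{V(x')}(u_{x'})\,dx'$ up to admissible errors. By \eqref{eq:identify}, \eqref{eq:window} and $|\Lambda^g|\leq C\jb k^{-2}$, this is $-Q_L^g+\mathcal O((\omega L)^{-1}\E)$.
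\end{proof}

\begin{thm}\label{T:model}
Under Assumption~\ref{A:model} there is $\sigma=\sigma(d,\kappa)\in(0,1)$ such that
\begin{equation*}
\Big|\Tr[\varphi g_1(H)]-\int\varphi\,W(V)\,dx+Q_{\hbar^{-1/2}}\Big|\leq C(\hbar/\omega)^\sigma\E .
\end{equation*}
\end{thm}
\begin{proof}
Let $\lambda=\hbar/\omega\in[\hbar,1]$ and $\delta_1=\epsilon_0\lambda^{\sigma_1}$, where $\sigma_1\in(0,\frac12]$ is chosen below. Let $\delta_0=2^{-l}\delta_1$, with $l\geq0$ an integer, be comparable to $\sqrt{\hbar\omega}$. Write $g_1=g+\tilde g$ with $\tilde g=g_1\zeta(\cdot/\delta_1)$. Then
\begin{equation*}
\tilde g=g_1\zeta(\cdot/\delta_0)+\sum_{\delta=2\delta_0,4\delta_0,\dots,\delta_1}\delta f(\cdot/\delta),\qquad f=g_1\,(\zeta-\zeta(2\,\cdot))\in C_0^\infty((-1,1)).
\end{equation*}
We apply Lemma~\ref{L:count} to the first term, whose Weyl term is $\mathcal O(\hbar^{-d}\delta_0^2)$, and Proposition~\ref{P:Fermi} to the others. This gives
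\begin{equation*}
\Big|\Tr[\varphi\tilde g(H)]-\int\varphi W_{\tilde g}(V)\Big|\leq C\hbar^{-d}\delta_0\omega+C\E\sum_\delta\eta(\delta)\leq C\big(\lambda^{1/2}+\lambda^{\kappa c_0/2}+\delta_1^{c_0}\big)\E .
\end{equation*}
To $g$ we apply Lemma~\ref{L:smooth} with $L=(\hbar\omega)^{-1/2}$. Since $\norm g_*\leq C\delta_1^{-N}$, the error is at most $C\delta_1^{-N}\lambda^{\kappa/2}\E$.

Next we replace $Q_L^g$ by $Q_L$. We have $W_{\tilde g}^{(j)}(t)=c_d\int\tilde g^{(j)}(e)(e-t)_+^{d/2-1}de$. For $j=1,2$ the measure $\tilde g^{(j)}$ has bounded variation, total mass zero and support in $[-\delta_1,0]$. So $W_{\tilde g}'$ and $W_{\tilde g}''$ are $\mathcal O(\delta_1^{1/2})$ for $t\geq-2M$. For $t\leq-1/(4M)$ all derivatives of $W_{\tilde g}$ are $\mathcal O(\delta_1^2)$. Hence $|\Lambda^{\tilde g}_{e,m}(V(x),k)|\leq C\delta_1^{1/2}\jb k^{-2}$, and $|Q_L^g-Q_L|\leq C\delta_1^{1/2}\E$ by \eqref{eq:window}.

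Finally, Lemma~\ref{L:Lambda} gives $|Q_L-Q_{\hbar^{-1/2}}|\leq C\lambda^{\kappa/4}\E$. The choice $\sigma_1=\kappa/(4N)$ completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{T:main} and Theorem~\ref{T:converse}}\label{S:proof}
\begin{proof}[Proof of Theorem~\ref{T:main}]
\emph{Construction of the model.} By linearity and a fixed partition of unity, we may assume that $\varphi$ is real and supported in $B(x_0,r)$, where $r$ is small and $B(x_0,5r)\subset\Omega$. Let $\psi\in C_0^\infty(B(x_0,4r))$ equal $1$ on $B(x_0,3r)$, with $|\nabla\psi|\leq C/r$. Put
\begin{equation*}
\tilde V=V(x_0)+\psi(V-V(x_0)),\qquad\tilde a=\mathbb P\big(\psi(a-a(x_0))\big)=\psi(a-a(x_0))-\nabla\Gamma .
\end{equation*}
Here $\Gamma$ is the Newtonian potential solving $\Delta\Gamma=\nabla\psi\cdot(a-a(x_0))$. The right-hand side is bounded by $Cr^{\kappa-1}$. So $\nabla\Gamma\in C^\kappa(\R^d)$ and $|\nabla\Gamma|\leq Cr^\kappa$, and $\Gamma$ is harmonic in $B(x_0,3r)$. After a gauge transformation of $\mathcal H_\hbar$ we may therefore assume that $U=(\tilde V,\tilde a)$ in this ball.

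Now dilate all lengths by $1/\hbar$, and call the resulting operator $\mathcal H$. For small $r$ and $\hbar$, the dilated functions $\tilde V$, $\tilde a$ and $\varphi$ satisfy Assumption~\ref{A:model} with $\omega=\omega_\hbar$. Here we use \eqref{eq:modulus} and $\omega_\hbar\leq C\hbar^\kappa$. Moreover $Q_{\hbar^{-1/2}}=\hbar^{-d}Q_\hbar(\varphi)$. By Theorem~\ref{T:model}, the estimate \eqref{eq:main} will follow from
\begin{equation}\label{eq:blackbox}
\big|\Tr[\varphi g_1(\mathcal H)]-\Tr[\varphi g_1(H)]\big|\leq C\hbar^{1-d}\omega .
\end{equation}

\emph{Comparison with the model.} Let $s_0=\sqrt{M+1}$, $S=(H+s_0^2)^{1/2}$ and $\mathcal S=(\mathcal H+s_0^2)^{1/2}$. Let $\psi_1$ be the indicator function of the dilate of $B(x_0,2r)$. Since $\mathcal H$ is closed, it agrees with $H$ on functions in $H^2$ with compact support in the dilate of $B(x_0,3r)$. Finite propagation speed for $H$ and uniqueness for the abstract wave equation give
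\begin{equation*}
\cos(t\mathcal S)\psi_1=\cos(tS)\psi_1,\qquad|t|<r/\hbar .
\end{equation*}
Hence $\Phi(\mathcal S)\psi_1=\Phi(S)\psi_1$ for every even $\Phi\in L^1(\R)$ with spectrum in $(-r/\hbar,r/\hbar)$.

Let $F(s)=g_1(s^2-s_0^2)$ and $F_\hbar=F*\hbar^{-1}\rho(\cdot/\hbar)$. Here $\rho$ is an even Schwartz function with spectrum in $(-r/2,r/2)$, integral $1$ and vanishing higher moments. The function $F$ is Lipschitz continuous and piecewise smooth, with corners at $\pm s_0$. Therefore
\begin{equation*}
|F-F_\hbar|\leq C\hbar\,\Theta,\qquad\Theta(s)\asymp\sum_\pm\jb{(s\pm s_0)/\hbar}^{-2d}.
\end{equation*}
We can take $\Theta$ even and with spectrum in $(-r/2\hbar,r/2\hbar)$, by convolving the last sum with a non-negative kernel of that spectrum.

The operator $\varphi\Theta(\mathcal S)^2=\varphi\Theta(S)\cdot\psi_1\Theta(S)$ is a product of two Hilbert--Schmidt operators. As $F/\Theta^2$ and $F_\hbar/\Theta^2$ are bounded, all traces in question exist. Since $\varphi F_\hbar(\mathcal S)=\varphi F_\hbar(S)$ and $\psi_1\Theta(\mathcal S)\psi_1=\psi_1\Theta(S)\psi_1$, the left-hand side of \eqref{eq:blackbox} is at most $C\hbar\Tr[\psi_1\Theta(S)\psi_1]$. The part $|H|\leq1$ of this trace is at most $C\hbar^{-d}\omega$, by Lemma~\ref{L:count} and a dyadic summation. The part $|H|>1$ is $\mathcal O(\hbar^d)$ by the diamagnetic bound. This proves \eqref{eq:blackbox}, and hence \eqref{eq:main}.

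\emph{Size of the second term.} We return to the original variables and to a general $\varphi$. Let $F=(\nabla V,\B)$ and $\norm F_{-1}=\norm{\jb{\hbar D}^{-1}F}$. For $\psi\in C_0^\infty(\Omega)$, the condition $\diver a=0$ and \eqref{eq:window} give
\begin{equation}\label{eq:equiv}
\hbar^2+\int\min(1,\hbar^2|\xi|^2)|\mathcal F[\psi U]|^2d\xi\asymp\hbar^2+\hbar^2\norm{\psi F}_{-1}^2\asymp\hbar^2+\hbar^2\int\norm{\vartheta_{x,\sqrt\hbar}\psi F}_{-1}^2\,dx .
\end{equation}
By Lemma~\ref{L:Lambda}, the $\xi$-integral in the definition of $Q_\hbar(\varphi)$ is comparable to $\norm{\vartheta_{x,\sqrt\hbar}F}_{-1}^2$. Taking $\psi=1$ near $\supp\varphi$ and using \eqref{eq:modulus}, we get $|Q_\hbar(\varphi)|\leq C\omega_\hbar^2$. For \eqref{eq:coercive} take $\psi=1$ near $K$, with support in $\{\varphi>0\}$, and use that multiplication by $\psi$ is uniformly bounded in $\norm\cdot_{-1}$.
\end{proof}

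\begin{proof}[Proof of Theorem~\ref{T:converse}]
If $\psi U\notin H^1$ for some $\psi\in C_0^\infty(\Omega)$, then $\omega_\hbar/\hbar\to\infty$ by \eqref{eq:modulus} and monotone convergence. So $i)$ follows from Theorem~\ref{T:main}.

We prove $ii)$ and $iii)$ together, with $s=1$ in $ii)$. By \eqref{eq:modulus} and \eqref{eq:equiv}, the stated regularity is equivalent to $\omega_\hbar(K)=\mathcal O(\hbar^s)$ for all compact $K\subset\Omega$. For $s=1$ it is enough to have this bound along a sequence. Sufficiency now follows from Theorem~\ref{T:main}, applied in a relatively compact neighbourhood of $\supp\varphi$.

For necessity we must take into account that the error in \eqref{eq:main} involves a larger set than the lower bound \eqref{eq:coercive}. Fix an open set $\Omega'$ with compact closure in $\Omega$. By the uniform boundedness principle there is $N$ such that
\begin{equation*}
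|R_\hbar(\varphi)|\leq C\hbar^{2s}\norm\varphi_{C^N}
\end{equation*}
for all $\varphi\in C_0^\infty(\Omega')$ and all small $\hbar$ under consideration. Let $\mathfrak m(K)=\omega_\hbar(K)^2-\hbar^2$, which is a finite measure.

Let $r\leq1$ and $B(x,4r)\subset\Omega'$. Rescaling this ball to $B(0,4)$ gives an operator that satisfies Assumption~\ref{A:main} with the same $M$ and with semiclassical parameter $\hbar/r$. We apply Theorem~\ref{T:main} to it, with a fixed test function that is non-negative and positive on $\overline{B(0,1)}$. Together with Young's inequality this gives, for every $\epsilon>0$,
\begin{equation*}
\mathfrak m(B(x,r))\leq\epsilon\,\mathfrak m(B(x,4r))+C_\epsilon\hbar^{2s}r^{-N},
\end{equation*}
provided that $\hbar\leq\hbar_0r$. For $\hbar>\hbar_0r$ the inequality is trivial, since then $\mathfrak m(B(x,r))\leq Cr^d\leq C\hbar^2$.

We conclude with a standard absorption argument, compare \cite{Si}. Let $Y<\infty$ be the supremum of $r^N\mathfrak m(B(x,r))$ over all balls with $r\leq1$ and $B(x,8r)\subset\Omega'$. For such a ball, $B(x,4r)$ is covered by $C_d$ balls of radius $r/2$ from the same family. Hence $Y\leq C_d2^N\epsilon Y+C_\epsilon\hbar^{2s}$. For small $\epsilon$ this gives $Y\leq C\hbar^{2s}$. Therefore $\omega_\hbar(K)=\mathcal O(\hbar^s)$ for every compact $K\subset\Omega'$.

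Finally, for $\gamma\in[0,1)$ and $t\geq-M$ we have $g_1(t)=c_\gamma\int_{-M}^0g_\gamma(t-E)|E|^{-\gamma}dE$. The hypothesis of $iv)$ thus gives $R_\hbar(\varphi)=\mathcal O(\hbar^{1+\gamma})$, and $iii)$ applies.
\end{proof}

\end{document}
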